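# THE FOLIATED BOGOMOLOV DECOMPOSITION IN ARBITRARY CODIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a regular holomorphic foliation with numerically trivial canonical bundle on a compact Kähler manifold is, on a finite étale cover, the product of a Calabi–Yau manifold and a foliation with hermitian flat tangent bundle. The rank and the codimension are arbitrary. Two conjectures of Druel, Pereira, Pym and Touzet on Poisson manifolds follow.

## 1) Introduction

### 1.1 THE THEOREMS OF BOGOMOLOV AND TOUZET

We call *Calabi–Yau* a simply connected compact Kähler manifold with trivial canonical bundle; a point is allowed. The model for our results is Bogomolov's decomposition (see [B]).

**Theorem 1.1.** *A compact Kähler manifold with zero real first Chern class has a finite étale cover of the form $V\times A$, with $V$ Calabi–Yau and $A$ a torus.*

Touzet [T]₁ proved a foliated counterpart in codimension one. A regular codimension one foliation with numerically trivial canonical bundle on a compact Kähler manifold is of one of three types. It comes from a linear foliation on the factor $A$ above, or it is transverse to a $\mathbb P^1$-bundle, or it is a fibration whose fibres have zero first Chern class.

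### 1.2 ARBITRARY CODIMENSION, EXAMPLES AND STATEMENT OF THE RESULTS

Throughout, $X$ is a connected compact Kähler manifold of dimension $n$. A foliation of rank $p\ge1$ and codimension $q=n-p$ is a saturated involutive subsheaf $\mathcal F\subset T_X$. It is *regular* if it is a subbundle. Its canonical bundle is $K_{\mathcal F}=(\det\mathcal F)^*$. The condition $c_1(K_{\mathcal F})=0$ in $H^2(X,\mathbb R)$ holds in the following examples.

i) $X=V\times Y$ with $V$ Calabi–Yau, and $\mathcal F=T_V$.

ii) $\mathcal F$ is regular and the bundle $\mathcal F$ is hermitian flat. This includes linear foliations on tori, suspensions over tori, and certain foliations that are linear along non-isotrivial families of abelian varieties [P,T].

iii) Products of the above, and their finite étale quotients.

There are no other regular examples.

**Theorem 1.2.** *Let $\mathcal F$ be a foliation on a compact Kähler manifold $X$, with $c_1(K_{\mathcal F})=0$. Assume that $\mathcal F$ is regular, or only that the closure of one leaf avoids the singular set. Then $\mathcal F$ is regular and the following hold.*

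*a) There is a finite étale cover $V\times Y\to X$, with $V$ Calabi–Yau, on which $\mathcal F$ becomes $T_V\oplus\mathcal F_Y$, where $\mathcal F_Y$ is a regular foliation on $Y$ with hermitian flat tangent bundle. The line bundle $K_{\mathcal F}$ is torsion.*

*b) $\mathcal F$ has a holomorphic complement in $T_X$. Every such complement $\mathcal G$ is integrable, and $T_X=\mathcal F\oplus\mathcal G$ is induced by a decomposition of the universal cover*
$$\tilde X=(\mathbb C^k\times V)\times M .$$
*The group $\pi_1(X)$ acts diagonally and preserves a complete Ricci-flat Kähler metric on $\mathbb C^k\times V$.*

The method also applies to Poisson structures, with no regularity assumption.

**Theorem 1.3.** *Let $\pi$ be a holomorphic Poisson structure on a compact Kähler manifold $X$, and let $2m$ be the smallest dimension of a symplectic leaf.*

*a) There is a holomorphic $2$-form $\eta$ on $X$ with $\eta^m\ne0$. In particular, $\pi$ has a zero if $h^{2,0}(X)=0$.*

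*b) The Poisson manifold $\tilde X$ is the product of a symplectic manifold $\mathbb C^k\times V$ of dimension $2m$, with $V$ Calabi–Yau, and a Poisson manifold whose bivector has a zero.*

Let us compare this with earlier work.

- When $K_X$ is pseudo-effective, regularity, the existence of a complement and the torsion of $K_{\mathcal F}$ go back to Loray, Pereira and Touzet [L,P,T].
- For projective $X$ with $K_X$ pseudo-effective, Pereira and Touzet [P,T] conjectured that a stable $\mathcal F$ with $c_1=0$ and $c_2\neq0$ has algebraic leaves. In that setting Druel [Dr] proved the decomposition a) in rank at most three. Höring and Peternell [H,P] proved algebraicity under a stronger stability assumption. Partial results in codimension two are in [T]₂ and [Dr].
- The closest work is that of Druel, Pereira, Pym and Touzet [D,P,P,T]₂. They treat numerically flat regular foliations on Kähler manifolds, and regular foliations of rank two on projective manifolds. They conjecture the non-vanishing of $h^{2j,0}(X)$ for $j\le m$ and the Poisson splitting of a cover of $X$. They prove these for projective manifolds of dimension at most $6$ and $5$ respectively, and in some further cases. The splitting in the presence of a compact simply connected leaf is in [D,P,P,T]₁.

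Theorem 1.3 proves the two Poisson conjectures. Theorem 1.2 proves the conjecture of Pereira and Touzet. Indeed, the summands $T_{\mathbb C^k}$ and $T_V$ of $\mathcal F$ descend to $X$, so stability and $c_2\ne0$ force $k=0$.

**Remark 1.1.** The flat factor is described in [D,P,P,T]₂, Theorem 1.1. The analytic closure of a leaf of $\mathcal F_Y$ is a finite étale quotient of an equivariant compactification of an abelian Lie group, foliated by a subgroup. In codimension one this gives back Touzet's list, up to finite étale cover. Either all leaves are compact, or one leaf of $\mathcal F_Y$ is Zariski dense. In the second case the Albanese map exhibits a cover of $Y$ as a torus, or as a $\mathbb P^1$-bundle transverse to the foliation.

**Remark 1.2.** We use Ou's characterisation of uniruled Kähler manifolds, quoted from the preprint [O], at one place (§4.3). It is not needed if $X$ is projective or $K_X$ is pseudo-effective. Nor is it needed for regularity, for the existence of a complement, or for Theorem 1.3 a). The preprint [OA] announces that any decomposition of $T_X$ into two integrable summands splits $\tilde X$. We do not use that result.

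### 1.3 PLAN OF THE PAPER

In Section 2 we solve a Monge–Ampère equation on a single leaf and deduce that the leaf is amenable. This shows that a holomorphic form supplied by Hodge theory does not vanish on $\mathcal F$, and yields a transverse foliation.

In Section 3 we construct a Ricci-flat metric on the leaves when $K_X$ is pseudo-effective. As in [T]₁ we use Yau's theorem, but the prescribed volume form is now degenerate. An $L^2$ identity takes the place of Bochner's formula.

Section 4 reduces the general case to this one, through a smooth model of the rational quotient on which the foliation stays regular. Sections 5 and 6 finish the proofs, using the Cheeger–Gromoll theorem as in [T]₁.

## 2) The transverse foliation

### 2.1 PRELIMINARIES

The following construction comes from [L,P,T] and [D,P,P,T]₂. Let $\Lambda$ be a hermitian flat line bundle and let $v\in H^0(X,\bigwedge^pT_X\otimes\Lambda)$. We always trivialise $\Lambda$ by flat frames of norm one.

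A Kähler form $\omega$ defines a $\Lambda^*$-valued $(p,0)$-form $v^\flat=\langle\,\cdot\,,v\rangle_\omega$. Its conjugate is a constant multiple of the contraction $\iota_v\omega^p$. Since $v$ is holomorphic, $\iota_v$ commutes with $\bar\partial$ up to sign, so $\partial v^\flat=0$. Hodge theory gives
$$v^\flat=\tau+\partial\beta \tag{2.1}$$
with $\beta$ smooth and $\tau$ holomorphic and uniquely determined. Changing $\omega$ in its class changes $\iota_v\omega^p$ by a $\bar\partial$-exact form. Hence $\tau$ depends only on $[\omega]$.

The holomorphic function
$$c=\tau(v)=\langle\tau,v^\flat\rangle_\omega$$
is constant. As $\tau$ is $L^2$-orthogonal to $\partial\beta$, we have $\int_X|\tau|^2\omega^n=c\int_X\omega^n$. Thus $c\ge0$, and
$$\int_X|v^\flat-\tau|^2_\omega\;\omega^n=\int_X\big(|v|_\omega^2-c\big)\,\omega^n . \tag{2.2}$$
This identity holds, with the same $\tau$ and $c$, for every Kähler form in the class. Our first task is to prove that $c\neq0$.

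### 2.2 AMENABILITY OF THE LEAVES

A complete Kähler manifold has *bounded geometry* if every point is the centre of a holomorphic chart, defined on a fixed ball, in which the metric is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives of each order. Write $C_b^\infty$ for the functions that are uniformly bounded in these charts, together with their derivatives of each order.

**Proposition 2.1.** *Let $(L,\omega)$ be a connected complete Kähler manifold of dimension $p$ and bounded geometry. Suppose that $\mathrm{Ric}(\omega)=i\partial\bar\partial h$ with $h\in C_b^\infty$. Then for each $\delta>0$ there is a compactly supported Lipschitz function $\chi\neq0$ with $\|d\chi\|_{L^2}\le\delta\|\chi\|_{L^2}$.*

We use the following theorem. Its last assertion follows from the generalised maximum principle.

**Theorem 2.1** (Cheng–Yau [C,Y], §4). *Let $(L,\theta)$ be complete Kähler of dimension $p$ and bounded geometry, and let $h\in C_b^\infty$. There is $\psi\in C_b^\infty$ such that $g=\theta+i\partial\bar\partial\psi$ is uniformly equivalent to $\theta$ and $g^p=e^{\psi+h}\theta^p$. Moreover $|\psi|\le\sup|h|$.*

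**Proof of Proposition 2.1.** Put $A=\sup|h|$ and apply Theorem 2.1 to $\theta=\varepsilon\omega$. The metric $g$ is complete, $|\psi|\le A$, and
$$\mathrm{Ric}(g)=-i\partial\bar\partial\psi=\theta-g\ge-g .$$
Fix $o\in L$. Let $B(r)$ be the $g$-ball of radius $r$ about $o$, and set
$$I_k(r)=\int_{B(r)}\theta^k\wedge g^{p-k}.$$
Let $\chi_r$ be the function of $d_g(o,\cdot)$ that equals $1$ on $B(r)$, equals $0$ outside $B(r+1)$, and is affine in between. Then $i\partial\chi_r\wedge\bar\partial\chi_r\le g$ almost everywhere.

We bound the $I_k$ in the manner of Chern, Levine and Nirenberg. For $k<p$, the form $S=\theta^k\wedge g^{p-k-1}$ is closed and positive. Integration by parts and the Cauchy–Schwarz inequality give
$$\begin{aligned}\int\chi_r^2e^{-\psi}(\theta-g)\wedge S&=\int e^{-\psi}\big(2\chi_r\,\mathrm{Re}(i\partial\chi_r\wedge\bar\partial\psi)-\chi_r^2\,i\partial\psi\wedge\bar\partial\psi\big)\wedge S\\&\le\int e^{-\psi}\,i\partial\chi_r\wedge\bar\partial\chi_r\wedge S .\end{aligned}$$
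Therefore $I_{k+1}(r)\le2e^{2A}I_k(r+1)$. Taking $\chi=\chi_1$, we obtain
$$\int i\partial\chi\wedge\bar\partial\chi\wedge\theta^{p-1}\le I_{p-1}(2)\le C_1I_0(p+1)\le C_2I_0(1)\le C_3\int\chi^2\theta^p .$$
The third inequality is the Bishop–Gromov comparison for $g$. The fourth uses $g^p\le e^{2A}\theta^p$. The constants depend only on $p$ and $A$.

Dividing by $\varepsilon^{p-1}$ gives
$$\int i\partial\chi\wedge\bar\partial\chi\wedge\omega^{p-1}\le C_3\,\varepsilon\int\chi^2\omega^p ,$$
and $\varepsilon>0$ is arbitrary. ∎

We return to the setting of §2.1. The idea of playing amenability against exactness of the volume form is classical in foliation theory; compare [Su].

**Proposition 2.2.** *Let $K\subset X$ be compact and non-empty. Suppose that each point of $K$ has a chart $D\times U$, with coordinates $(z,w)$ and $D\subset\mathbb C^p$, in which $K$ is a union of plaques $D\times\{w\}$ and $v|_K$ is a nowhere vanishing multiple of $\partial_{z_1}\wedge\dots\wedge\partial_{z_p}$. Then $c>0$.*

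**Proof.** The plaques glue into immersed leaves. Let $L$ be one of them. Since $K$ is compact, $(L,\omega)$ is complete and of bounded geometry, and $h=-\log|v|^2$ belongs to $C_b^\infty$. We have $\mathrm{Ric}(\omega|_L)=i\partial\bar\partial h$.

Let $\Omega$ be the $\Lambda^*$-valued holomorphic volume form on $L$ dual to $v$. Restrict (2.1) to $L$ and multiply by $\bar\Omega$. This gives
$$(|v|^2-c)\,\Omega\wedge\bar\Omega=d(\beta\wedge\bar\Omega).$$
The form $|v|^2\,\Omega\wedge\bar\Omega$ is a non-zero constant multiple of $\omega^p|_L$. So if $c=0$, then $\omega^p=d\gamma$ on $L$ with $\gamma$ bounded. Every compactly supported Lipschitz function $\chi$ then satisfies
$$\int_L\chi^2\omega^p=-2\int_L\chi\,d\chi\wedge\gamma\le C\,\|\chi\|_{L^2}\|d\chi\|_{L^2}.$$
This contradicts Proposition 2.1. ∎

### 2.3 COMPLEMENTS

Let $\mathcal F$ be as in Theorem 1.2. The bundle $\Lambda=K_{\mathcal F}$ is hermitian flat. Let $v$ be the section given by $\det\mathcal F\to\bigwedge^pT_X$. Proposition 2.2 applies to the closure of the given leaf, so $c>0$. In the language of [D,P,P,T]₂, the foliation is *cohomologically Kähler*. We draw the same consequences as in that paper.

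First, $v$ has no zero, because $\tau(v)=c$. It is decomposable everywhere by continuity, so it defines a subbundle of $T_X$. This subbundle equals the saturated sheaf $\mathcal F$. Thus $\mathcal F$ is regular.

Next, $\tau$ restricts to a volume form on $\mathcal F$. Hence
$$\mathcal G_\tau=\{\xi\in T_X:\ \tau(\xi\wedge\xi')=0\ \text{ for all }\xi'\in\textstyle\bigwedge^{p-1}\mathcal F\}$$
is a holomorphic complement of $\mathcal F$.

Finally, let $\mathcal G$ be any holomorphic complement. The $p$-th exterior power of the projection $T_X\to\mathcal F$ is a $\Lambda^*$-valued holomorphic $p$-form $\sigma$ with kernel $\mathcal G$. It is closed because $X$ is compact Kähler, so $\mathcal G$ is integrable. We can therefore cover $X$ by *adapted charts*. These are products of polydiscs $D\times U$ in which
$$\mathcal F=\ker dw,\qquad\mathcal G=\ker dz,\qquad\sigma=dz_1\wedge\dots\wedge dz_p,\qquad v=\partial_{z_1}\wedge\dots\wedge\partial_{z_p}.$$
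The changes of the coordinate $z$ have locally constant Jacobian of modulus one.

## 3) The Ricci-flat metric when $K_X$ is pseudo-effective

We call *Ricci-flat form for $\mathcal F$* a smooth closed semi-positive $(1,1)$-form $\alpha$ on $X$ such that $\ker\alpha$ is a holomorphic complement of $\mathcal F$ and $|v|_\alpha$ is constant. In a chart adapted to $\ker\alpha$, it is a Kähler form in the variable $z$ alone, with constant determinant.

**Proposition 3.1.** *Let $\mathcal F$ be regular with $c_1(K_{\mathcal F})=0$. If $K_X$ is pseudo-effective, there is a Ricci-flat form for $\mathcal F$.*

Smoothness will come from the next result, combined with Schauder theory.

**Theorem 3.1** (Wang [W]). *A continuous plurisubharmonic weak solution of $\det(u_{a\bar b})=\text{constant}>0$ with bounded Laplacian is locally of class $C^{2,\gamma}$ for some $\gamma>0$.*

**Proof of Proposition 3.1.** Fix a Kähler form $\omega$, and use charts adapted to $\mathcal G_\tau$.

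*Step 1: an invariant measure.* This step is Demailly's argument [De]. The determinant $K_X\otimes K_{\mathcal F}^*$ of the conormal bundle is pseudo-effective. So there is a global positive current given locally by
$$T=i^{q^2}e^{\varphi}\,dw\wedge d\bar w,\qquad dw=dw_1\wedge\dots\wedge dw_q,$$
with $\varphi$ plurisubharmonic.

The current $i\partial\bar\partial T$ is positive, and $\int i\partial\bar\partial T\wedge\omega^{p-1}=0$. Hence it vanishes, and $e^\varphi$ is pluriharmonic on almost every plaque. A positive pluriharmonic function with plurisubharmonic logarithm is constant. So $e^\varphi$ is independent of $z$, and $dT=0$.

Write $i^{p^2}\sigma\wedge\bar\sigma\wedge T=e^\psi\omega^n$. The function $\psi$ is quasi-plurisubharmonic. We scale $T$ so that $\int e^\psi\omega^n=\int\omega^n$. For any Kähler form $\omega'\in[\omega]$, multiply the corresponding equation (2.1) by the closed current $\bar\sigma\wedge T$ and integrate. We find
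$$\int_X\big(|v|^2_{\omega'}-c\big)\,e^\psi\omega^n=0. \tag{3.1}$$

*Step 2: a bounded sequence of metrics.* By [B,K], $\psi$ is a decreasing limit of smooth functions $\psi_j$ with $i\partial\bar\partial\psi_j\ge-C\omega$. Here and below, constants are independent of $j$. After adding constants that tend to $0$, we may assume $\int e^{\psi_j}\omega^n=\int\omega^n$.

Yau's theorem [Y] gives Kähler forms $\omega_j=\omega+i\partial\bar\partial u_j$ with $\omega_j^n=e^{\psi_j}\omega^n$ and $\sup u_j=0$. The densities are uniformly bounded above, so $|u_j|\le C$ by [K]. We claim that
$$\omega_j\le C\omega. \tag{3.2}$$

This estimate is known (see [Pa]), and we recall the proof. We have $\mathrm{Ric}(\omega_j)=\mathrm{Ric}(\omega)-i\partial\bar\partial\psi_j\le C\omega$. The Aubin–Yau inequality, in Siu's form [Si], gives
$$\Delta_{\omega_j}\log\mathrm{tr}_\omega\omega_j\ \ge\ -\frac{\mathrm{tr}_\omega\mathrm{Ric}(\omega_j)}{\mathrm{tr}_\omega\omega_j}-C\,\mathrm{tr}_{\omega_j}\omega\ \ge\ -C'\,\mathrm{tr}_{\omega_j}\omega .$$
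At a maximum point of $\log\mathrm{tr}_\omega\omega_j-(C'+1)u_j$ we therefore have $\mathrm{tr}_{\omega_j}\omega\le n(C'+1)$. At that point $\mathrm{tr}_\omega\omega_j\le n\,e^{\psi_j}(\mathrm{tr}_{\omega_j}\omega)^{n-1}$ is bounded. Together with $|u_j|\le C$, this proves (3.2).

*Step 3: asymptotic orthogonality.* Let $v_j^\flat$ be the form $v^\flat$ for $\omega_j$. By (2.2) and (3.1),
$$\int_X|v_j^\flat-\tau|^2_{\omega_j}\,\omega_j^n=\int_X\big(|v|^2_{\omega_j}-c\big)\big(e^{\psi_j}-e^\psi\big)\,\omega^n .$$
The right side tends to $0$, since $|v|_{\omega_j}$ is bounded by (3.2) and $e^{\psi_j}\to e^\psi$ in $L^1$. Again by (3.2), the $\omega_j$-norm of a form dominates a fixed multiple of its $\omega$-norm. Since $e^\psi>0$ almost everywhere, a subsequence satisfies
$$v_j^\flat\to\tau\quad\text{almost everywhere.}$$

In an adapted chart, consider the uniformly bounded matrices
$$A_j=\big(\langle\partial_{z_a},\partial_{z_b}\rangle_{\omega_j}\big),\qquad B_j=\big(\langle\partial_{w_l},\partial_{z_b}\rangle_{\omega_j}\big).$$
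We have $v_j^\flat(v)=\det A_j$. Now replace the factor $\partial_{z_a}$ of $v$ by $\partial_{w_l}$. On the resulting $p$-vector, $v_j^\flat$ takes the value $(B_jA_j^{-1})_{la}\det A_j$, by Cramer's rule. The form $\tau$ vanishes on it, by the definition of $\mathcal G_\tau$. As $c>0$ and $A_j$ is bounded, we conclude that
$$\det A_j\to c,\qquad B_j\to0\qquad\text{almost everywhere.} \tag{3.3}$$

*Step 4: the limit.* The functions $u_j$ and their Laplacians are uniformly bounded. So we may assume that $u_j\to u$ uniformly. The current $\omega_\infty=\omega+i\partial\bar\partial u$ has bounded coefficients. Let $\alpha$ be the pull-back of $\omega_\infty|_{\mathcal F}$ by the projection $T_X\to\mathcal F$ along $\mathcal G_\tau$.

Let $\phi_j\to\phi$ be the corresponding local potentials of $\omega_j$ and $\omega_\infty$. By (3.3), $\partial^2\phi/\partial w_l\partial\bar z_b=0$. Hence the hermitian matrix $(\partial^2\phi/\partial z_a\partial\bar z_b)$ is killed by each $\partial_{w_l}$, and by conjugation also by each $\partial_{\bar w_l}$. So $\alpha$ depends on $z$ alone. As $\phi$ is continuous, $\alpha=i\partial\bar\partial\phi(\cdot,w)$ for every $w$. In particular $\alpha$ is closed.

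By Fubini we can choose $w$ such that $\det A_j(\cdot,w)\to c$ almost everywhere. This convergence is bounded. The Monge–Ampère operator is continuous under uniform convergence [B,T], so $\phi(\cdot,w)$ is a weak solution of $\det(\phi_{a\bar b})=c$. Its Laplacian is bounded, so it is smooth by Theorem 3.1. Thus $\alpha$ is smooth, its kernel is $\mathcal G_\tau$, and $|v|^2_\alpha=c$. ∎

## 4) The Ricci-flat metric in general

### 4.1 THE RATIONAL QUOTIENT

We write $\mathcal B(E)$ for Barlet's space of compact cycles of a complex manifold $E$ [Ba]. Cycles of bounded volume supported in a fixed compact set form a compact subset of $\mathcal B(E)$ (Bishop; see [Li]). We need four further results.

**(A)** (Campana [Ca], with [G,H,S].) *There are a dense Zariski open set $X^0\subset X$ and a proper submersion $f:X^0\to Z^0$ whose fibres are rationally connected projective manifolds. The fibres identify $Z^0$ with a Zariski open subset of a compact irreducible component $\mathcal Z$ of $\mathcal B(X)$. The map $f:X\dashrightarrow\mathcal Z$ is meromorphic, and $\mathcal Z$ is not uniruled.* Each fibre $R$ is simply connected and has $\chi(\mathcal O_R)=1$.

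**(B)** (Varouchas [V].) *The space $\mathcal Z$ is Kähler. A compact reduced complex space that is finite or projective over a Kähler space is Kähler.*

**(C)** (Functorial resolution; see [Te], §5.) *A reduced complex space has a resolution by blow-ups, finite in number over each compact set. It is an isomorphism over the smooth locus and commutes with smooth morphisms.*

**(D)** ([B,D,P,P] in the projective case, Ou [O] in general.) *A compact Kähler manifold that is not uniruled has pseudo-effective canonical bundle.*

On an arbitrary resolution of $\mathcal Z$, the induced foliation may be singular and its canonical class may be non-zero. We need a better model.

**Proposition 4.1.** *Let $\mathcal F$ be regular with $c_1(K_{\mathcal F})=0$. There is a compact Kähler manifold $Z$, bimeromorphic to $\mathcal Z$, with a regular foliation $\mathcal F_Z$ of rank $p$ whose determinant is hermitian flat. Moreover, if $X^1\supset X^0$ denotes the open set where $f:X\dashrightarrow Z$ is holomorphic, then:*

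*1. On $X^1$, $df$ maps $\mathcal F$ isomorphically onto $f^*\mathcal F_Z$, and is isometric on determinants.*

*2. Each point of $X$ has a foliated chart in which every plaque of $\mathcal F$ that meets $X^0$ lies in $X^1$.*

### 4.2 PROOF OF PROPOSITION 4.1

Let $r$ be the dimension of the fibres of $f$. If $r=0$, take $Z=X$. Assume $r>0$, and fix a complement $\mathcal G$ of $\mathcal F$.

*Step 1: the fibres are tangent to $\mathcal G$.* Through a general point of a fibre $R$ passes a curve $\nu:\mathbb P^1\to R$ with $\nu^*T_R$ ample. The normal bundle of $R$ is trivial, so $\nu^*T_X$ is nef. Its quotient $\nu^*\mathcal F$ is nef of degree zero, hence trivial. The projection $\nu^*T_R\to\nu^*\mathcal F$ is therefore zero, and $T_R\subset\mathcal G$.

*Step 2: unfolding the holonomy.* We want to move cycles along $\mathcal F$. But $\mathcal G$ may have holonomy along a degenerate fibre, so we first pass to the holonomy covers of its leaves.

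Cover $X$ by finitely many adapted charts $D_i\times U_i$, and put $\mathcal T=\bigsqcup D_i$. Let $\mathcal H$ be the holonomy groupoid of $\mathcal G$ on $\mathcal T$. It is generated by the germs of the changes of the coordinate $z$.

Let $E$ be the space of germs, at points of $X$, of the maps $h\circ z$ to $\mathcal T$, where $z$ is a chart projection and $h\in\mathcal H$. With the sheaf topology, $E$ is a complex manifold. It is Hausdorff by analytic continuation. Taking the source and the value of a germ defines a local biholomorphism $e:E\to X$ and a submersion $s:E\to\mathcal T$. The fibres of $s$ are the holonomy covers of the leaves of $\mathcal G$.

A holonomy map $h:O\to O'$ acts by composition, as a biholomorphism $s^{-1}(O)\to s^{-1}(O')$. Two points in the same fibre of $e$ differ by a unique element of $\mathcal H$. The action is proper: for $K\subset E$ compact, the pairs $(h,x)$ with $x,hx\in K$ form the compact set $K\times_XK$.

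The vector fields $\partial_{z_a}$ on $\mathcal T$ lift uniquely to commuting holomorphic vector fields $\xi_a$ on $E$ tangent to $e^*\mathcal F$. Let $\Phi_t$, for small $t\in\mathbb C^p$, be their joint local flow. The groupoid $\mathcal H$ preserves their span. It multiplies $\xi_1\wedge\dots\wedge\xi_p$ by constants of modulus one.

*Step 3: the space of lifted fibres.* Each fibre $R$ is simply connected and lies in a leaf of $\mathcal G$. So $e^{-1}(R)$ is a disjoint union of copies of $R$, permuted simply transitively by $\mathcal H$. Let $W^0\subset\mathcal B(E)$ be the set of all these copies. The map $e$ is injective near each of them. Hence $W^0$ is open, and the direct image $e_*:W^0\to Z^0$ is a local biholomorphism.

Let $W$ be the union of the irreducible components of $\mathcal B(E)$ that meet $W^0$. Then $e_*$ maps $W$ holomorphically to $\mathcal Z$. A cycle with direct image $R$ is a lift of $R$. So $W^0=e_*^{-1}(Z^0)$ is a dense Zariski open subset of $W$. It follows that all cycles in $W$ are connected and have the same volume for $e^*\omega$.

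Each of these cycles lies in a fibre of $s$. This defines a holomorphic map $s:W\to\mathcal T$ and an action of $\mathcal H$ on $W$. The action is proper because it is proper on $E$. We claim:

$(*)$ *The cycles of $W$ that meet a given compact set $K\subset E$ form a compact subset of $W$.*

Indeed, the fibres of $s$ are complete and have uniformly bounded geometry. By Lelong's lower bound for the volume of an analytic set in a ball, connected cycles of fixed volume have diameter at most some $\ell$ in these fibres. The points at fibrewise distance at most $\ell$ from $K$ form a compact set, the image of a disc bundle under the fibrewise exponential map. Bishop's theorem now gives $(*)$.

Taking $K$ with $e(K)=X$, we see that a compact subset of $W$ meets every orbit of $\mathcal H$.

The local flow $\Phi_t$ acts holomorphically on $\mathcal B(E)$. It preserves each irreducible component, so it preserves $W$. Since $s(\Phi_tC)=s(C)+t$, the map $(t,C)\mapsto\Phi_tC$ identifies $W$ locally with the product of a polydisc in $\mathbb C^p$ and a fibre of $s$.

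*Step 4: resolution and quotient.* Let $\hat W\to W$ be the resolution given by (C). By functoriality, $\mathcal H$ acts on each stage. Only finitely many blow-ups occur, since a compact set meets all orbits. The resolution respects the local product structure. So the vector fields of the flow lift to $\hat W$, where they commute and are everywhere independent.

At each stage the action of $\mathcal H$ is proper and cocompact. The quotient is therefore a compact complex space, locally a quotient by a finite stabiliser. Put
$$Z=\hat W/\mathcal H .$$

The map $W/\mathcal H\to\mathcal Z$ is an isomorphism over $Z^0$. Its fibres are countable, since the preimage in $E$ of the support of a cycle has countably many irreducible components, all of dimension $r$. Hence this map is finite.

For each blow-up, a power of the tautological line bundle descends to the quotient and is relatively ample there. So the maps between successive quotients are projective. By (B), $Z$ is a compact Kähler space, bimeromorphic to $\mathcal Z$.

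*Step 5: the action on $\hat W$ is free.* Otherwise some $h\in\mathcal H$ of prime order $d$ fixes a point of $\hat W$. Put $\zeta=e^{2\pi i/d}$. In suitable coordinates centred at this point, $h$ acts as $\mathrm{diag}(\zeta^{a_1},\zeta^{a_2},\dots)$ with $1\le a_i\le d$.

Choose a point $(b_1,b_2,\dots)$ of $W^0$ close to the origin. The disc $t\mapsto(b_1t^{a_1},b_2t^{a_2},\dots)$, $|t|<2$, gives a family of cycles $C_t$ with $C_1\in W^0$ and $C_{\zeta t}=hC_t$. Consider the reduced space
$$\mathcal Y=\{(t,x):\ x\in|C_t|\}.$$
It is proper over the disc. It is also flat, since it has pure dimension $r+1$ and its fibres have dimension $r$. Its scheme-theoretic central fibre therefore satisfies
$$\chi(\mathcal O_{\mathcal Y_0})=\chi(\mathcal O_{C_1})=1 .$$

The automorphism $(t,x)\mapsto(\zeta t,hx)$ generates a free action of $\mathbb Z/d$ on $\mathcal Y_0$, because $\mathcal H$ acts freely on $E$. But the Euler characteristic of a coherent sheaf is multiplicative under finite étale covers of compact complex spaces. (Dévissage and resolution reduce this to the Hirzebruch–Riemann–Roch theorem.) So $d$ divides $1$, a contradiction.

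Thus $Z$ is a manifold. The span of the lifted vector fields descends to a regular foliation $\mathcal F_Z$. Declaring their exterior product to have norm one defines a flat metric on $\det\mathcal F_Z$.

*Step 6: properties 1 and 2.* Over $X^0$, the map $f$ is induced by the map $\hat f$ that sends $x\in e^{-1}(X^0)$ to the unique cycle of $W^0$ through $x$. Since $W^0$ is open, $\hat f$ commutes with $\Phi_t$ for small $t$. This proves property 1 on $X^0$, and hence on $X^1$ by continuity.

Let $K$ be a compact neighbourhood of a point of $E$. By $(*)$, there is $\delta>0$ such that $\Phi_t$ is defined for $|t|<\delta$ at all points of $\hat W$ whose cycle meets $K$. Choose a product chart $D\times U\subset K$ around the point, on which $e$ is injective, with $z=s$ and $\operatorname{diam}D<\delta$. If $(z_0,w_0)$ lies over $X^0$, the map
$$(z,w)\mapsto\Phi_{z-z_0}\hat f(z_0,w)$$
is holomorphic near $D\times\{w_0\}$ and equals $\hat f$ near $(z_0,w_0)$. Its projection to $Z$ agrees with the meromorphic map $f$ by the identity principle. This proves property 2. ∎

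### 4.3 LIFTING THE METRIC

**Proposition 4.2.** *Every regular foliation $\mathcal F$ with $c_1(K_{\mathcal F})=0$ on a compact Kähler manifold has a Ricci-flat form.*

**Proof.** Take $Z$ as in Proposition 4.1. If $X$ is projective, then $Z$ is Moishezon and Kähler, hence projective. By (A) and (D), $K_Z$ is pseudo-effective. Proposition 3.1 gives a Ricci-flat form $\alpha_Z$ for $\mathcal F_Z$.

On $X^1$, put $\alpha=f^*\alpha_Z$. By property 1, $|v|_\alpha$ is a positive constant. The kernel of $\alpha$ is the kernel of the holomorphic projection
$$T_X\to f^*T_Z\to f^*\mathcal F_Z\simeq\mathcal F .$$
The set $X\setminus X^1$ has codimension at least two, so this projection extends to $X$. Its kernel $\mathcal G'$ is a holomorphic complement of $\mathcal F$.

Take a chart $D\times U$ adapted to $\mathcal G'$ and contained in a chart given by property 2. Let $U^0$ be the set of $w\in U$ whose plaque meets $X^0$. It is the complement of a proper analytic subset, so it is dense and connected.

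On $D\times U^0\subset X^1$, the form $\alpha$ is closed and has kernel $\ker dz$. It is therefore the pull-back of a Kähler form on $D$ with constant determinant. Hence $\alpha$ extends to a Ricci-flat form on $X$. ∎

## 5) Proof of Theorem 1.2

Regularity, and the existence and integrability of complements, were proved in §2.3. We use two results of Riemannian geometry.

**Theorem 5.1** (Blumenthal–Hebda [B,H]). *Suppose that a complete simply connected Riemannian manifold carries a totally geodesic foliation with integrable orthogonal complement. Then it is diffeomorphic to a product in which the two foliations are those of the factors.*

**Theorem 5.2** (Cheeger–Gromoll [C,G]). *Let $N$ be a complete simply connected Ricci-flat Kähler manifold whose isometry group acts cocompactly. Then $N=\mathbb C^k\times V$ holomorphically and isometrically, with $V$ Calabi–Yau. Every isometry respects this product.*

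The second statement is the form used in the proof of [T]₁, Proposition 3.2. The splitting theorem gives a factor $V$ without lines. If $V$ were non-compact, translates of a ray would converge to a line.

Let $\alpha$ be a Ricci-flat form for $\mathcal F$, with kernel $\mathcal G$. Give $T_X=\mathcal F\oplus\mathcal G$ the hermitian metric $\alpha|_{\mathcal F}\oplus\omega|_{\mathcal G}$. In adapted charts its first block depends on $z$ alone, so $\mathcal F$ is totally geodesic. Theorem 5.1 gives $\tilde X=N\times M$, with $\mathcal F$ tangent to $N$ and $\mathcal G$ tangent to $M$. This decomposition is holomorphic because both foliations are.

The form $\alpha$ comes from a complete Ricci-flat Kähler metric on $N$. The group $\pi_1(X)$ preserves both foliations, so it acts diagonally. Its action on $N$ is isometric and cocompact. By Theorem 5.2, $N=\mathbb C^k\times V$.

By Bochner's theorem, $V$ has no non-zero Killing or holomorphic vector field. In particular its isometry group is finite. So the kernel $\Gamma$ of $\pi_1(X)\to\mathrm{Isom}(V)$ has finite index. The group $\Gamma$ acts freely and properly discontinuously on $\mathbb C^k\times M$, and
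$$\tilde X/\Gamma=V\times Y,\qquad Y=(\mathbb C^k\times M)/\Gamma .$$

The group $\Gamma$ acts on $\mathbb C^k$ by unitary affine maps. Hence $T_{\mathbb C^k}$ descends to a regular foliation $\mathcal F_Y$ with hermitian flat tangent bundle. Such a foliation has torsion canonical bundle ([D,P,P,T]₂, Theorem 1.1). So $K_{\mathcal F}$ is torsion on $V\times Y$, and by taking norms it is torsion on $X$. This proves a). It also proves b) for every complement that is the kernel of a Ricci-flat form.

It remains to show that every holomorphic complement is such a kernel. Let $P:T_X\to\mathcal F$ be any holomorphic projection. It suffices to prove that $P^*(\alpha|_{\mathcal F})$ is closed, and we may do so on $V\times Y$. There $P=(P_V,P_Y)$, with values in $T_V\oplus\mathcal F_Y$.

Since $H^0(V,T_V)=0$, the map $P_V$ vanishes on $T_Y$. It is thus the canonical projection. The map $P_Y$ is a holomorphic $1$-form with values in a hermitian flat bundle, so it is closed. Let $\theta_1,\dots,\theta_k$ be its components in a flat unitary frame, and let $\alpha_V$ be the Kähler form of $V$. Then
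$$P^*(\alpha|_{\mathcal F})=\alpha_V+i\sum_a\theta_a\wedge\bar\theta_a ,$$
which is closed. ∎

## 6) Proof of Theorem 1.3

We may assume $m>0$.

a) Apply §2.1 to $v=\pi^m$, with $\Lambda$ trivial. The set $K=\{\pi^{m+1}=0\}$ is compact and non-empty, and $\pi$ has rank exactly $2m$ along it. By Weinstein's local splitting theorem [We], near a point of $K$ the manifold is the product of a symplectic polydisc $D$ of dimension $2m$ and a Poisson manifold $(U,\pi_U)$. There $K=D\times\{\pi_U=0\}$. So Proposition 2.2 applies, and $\tau(\pi^m)>0$.

Let $\eta$ be the holomorphic $2$-form given by (2.1) for the bivector $\pi$. Then $v^\flat=(\pi^\flat)^m$ differs from $\eta^m$ by a $\partial$-exact form. Hence $\tau=\eta^m$, and
$$\eta^m(\pi^m)>0. \tag{6.1}$$

b) We pass from $\eta$ to a splitting of $T_X$ by the method of [D,P,P,T]₁. View $\eta$ and $\pi$ as bundle maps, and put $A=\pi\circ\eta\in\mathrm{End}(T_X)$. Its characteristic polynomial is constant on $X$. At a point of $K$, the image of $\pi$ has dimension $2m$, and $\eta$ is non-degenerate on it by (6.1). So $A$ has exactly $2m$ non-zero eigenvalues, counted with multiplicity.

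Thus $T_X=\mathcal F\oplus\mathcal G$, where $\mathcal F=\operatorname{im}A^n$ has rank $2m$ and $\mathcal G=\ker A^n$. The projections are polynomials in $A$, and $A\pi=\pi A^t$. Hence
$$\pi=\pi_{\mathcal F}+\pi_{\mathcal G}\in\textstyle\bigwedge^2\mathcal F\oplus\bigwedge^2\mathcal G .$$
Since $\mathcal F\subset\operatorname{im}\pi$, the bivector $\pi_{\mathcal F}$ is non-degenerate on $\mathcal F$. In particular $\det\mathcal F$ is trivial.

The inverse of $\pi_{\mathcal F}$ is a holomorphic $2$-form on $X$ with kernel $\mathcal G$, and it is closed. So $\mathcal G$ is integrable and transversely symplectic. Consequently the Poisson bracket of two local first integrals of $\mathcal G$ is again a first integral. Their Hamiltonian vector fields span $\mathcal F$, so $\mathcal F$ is integrable.

Theorem 1.2 b) now gives $\tilde X=N\times M$ with $N=\mathbb C^k\times V$, compatibly with $\mathcal F\oplus\mathcal G$. The bivector $\pi_{\mathcal F}$ comes from a symplectic structure on $N$. Hamiltonian vector fields of local functions on $N$ preserve $\pi$ and $\pi_{\mathcal F}$, hence also $\pi_{\mathcal G}$. So $\pi_{\mathcal G}$ comes from a Poisson structure on $M$. It vanishes at the points lying over $K$. ∎
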